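\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\lgg}{lg}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Pf}{\mathbf P}
\newcommand{\Ef}{\mathbf E}
\newcommand{\mm}{\mathsf m}
\newcommand{\wh}{\widehat}

\begin{document}

\title[The metric completion of the Hitchin component]{Cusped Hitchin representations and the metric completion of the Hitchin component}
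\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quotient of the Hitchin component of a closed surface by the mapping class group has compact metric completion. This holds for the pressure metric of any non-negative combination of fundamental weights. For the spectral radius pressure metric, we also locate the cusped Hitchin components in the completion. Those obtained by pinching a non-separating multicurve embed and inherit their own pressure metrics. The others do not embed, and the completion is strictly larger than the image of the augmented Hitchin component.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we study the metric completion of the Hitchin component $\Hc_d(S)$ of a closed oriented surface $S$ of genus at least two. When $d=2$, the pressure metric is a multiple of the Weil-Petersson metric, and Masur's theorem \cite{masur} gives two facts. The completion is the augmented Teichm\"uller space, and its quotient by the mapping class group $\Mod(S)$ is compact. Canary, Zhang and Zimmer \cite{CZZ} developed their theory of cusped Hitchin representations with a higher rank version of this theorem in mind. Bray, Canary, Kao and Martone \cite{BCKM2} then built pressure metrics on cusped Hitchin components, aiming to find them on the strata of the completion (see also \cite{canary} and \cite[Problem 5]{BCS}). We prove that the second fact holds for every $d$, and we determine what becomes of each stratum in the first.

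We now describe our results precisely. Let $d\ge3$, let $\mathfrak a$ be the space of traceless real diagonal $d\times d$ matrices, and let $\omega_k$ be the fundamental weights. Throughout,
$$\phi=\sum_{k=1}^{d-1}t_k\omega_k\ne0,\qquad t_k\ge0.$$
The spectral radius $\omega_1$ and the Hilbert length $\omega_1+\omega_{d-1}$ are examples. Let $\ell_\rho(\gamma)$ be the value of $\phi$ on the Jordan projection of $\rho(\gamma)$. The entropy $h(\rho)$ is the exponential growth rate of the number of conjugacy classes with $\ell_\rho\le T$. The intersection $I(\rho,\eta)$ is the limit of the average of $\ell_\eta/\ell_\rho$ over these classes. The \emph{pressure form} $\Pb$ of Bridgeman, Canary, Labourie and Sambarino \cite{BCLS} is the Hessian at $\rho$ of the analytic function $\eta\mapsto h(\eta)I(\rho,\eta)/h(\rho)$, which is minimal at $\rho$. It is Riemannian when $\phi=\omega_1$. In general it defines a path pseudo-metric, and we let $\overline{\Hc}_d(S)$ denote the metric completion.

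\begin{theorem}\label{thm:compact}
Every sequence in $\Hc_d(S)$ has a subsequence which, after applying mapping classes, converges in $\overline{\Hc}_d(S)$. Equivalently, the metric completion of $\Hc_d(S)/\Mod(S)$ is compact.
\end{theorem}

Unlike moduli space, $\Hc_d(S)/\Mod(S)$ has many divergent sequences along which no curve is pinched. The theorem says that all of these directions are at finite distance and fit together into a compact space. As a by-product, the distance to the Fuchsian locus is bounded, contrary to a conjecture in \cite[Section 5]{canary}.

If $\Cc$ is a multicurve, let $\Hc_d(S-\Cc)$ be the product of the cusped Hitchin components of the components of $S-\Cc$. The \emph{augmented Hitchin component} $\Hc_d^{\rm aug}(S)$ is the union of these strata, including $\Cc=\emptyset$. A sequence converges to $\rho_\infty\in\Hc_d(S-\Cc)$ if its multicurves eventually lie in $\Cc$ and its restrictions to the components of $S-\Cc$ converge to $\rho_\infty$ up to conjugacy.

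\begin{theorem}\label{thm:aug}
Let $\phi=\omega_1$.
\begin{enumerate}
\item The inclusion of $\Hc_d(S)$ extends to a continuous $\Mod(S)$-equivariant map $\iota:\Hc_d^{\rm aug}(S)\to\overline{\Hc}_d(S)$.
\item Suppose that $S-\Cc$ is connected and $\rho_\infty\in\Hc_d(S-\Cc)$. A sequence in $\Hc_d(S)$ converges to $\iota(\rho_\infty)$ if and only if it converges to $\rho_\infty$, and $\rho_\infty$ is the only preimage of $\iota(\rho_\infty)$. Moreover, $\iota$ preserves the length of smooth paths in $\Hc_d(S-\Cc)$, measured in the pressure metric of \cite{BCKM2}.
\item Suppose that $S-\Cc$ is disconnected. Where one component has strictly larger entropy than all the others, $\iota|_{\Hc_d(S-\Cc)}$ is locally independent of the other components. In particular, $\iota$ is not injective on this stratum.
\item The map $\iota$ is not surjective.
\end{enumerate}
\end{theorem}

So the analogue of Masur's description holds at a stratum exactly when the multicurve is non-separating. We do not list all the points of the completion, and our methods do not apply to the simple root pressure metrics.

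The main difficulty is that no thermodynamic quantity is controlled a priori as $\rho$ degenerates. We code geodesics using a pants decomposition chosen for $\rho$, so that the length of a geodesic is the logarithm of a sum of positive terms. Up to a small error, this logarithm is the sum of a tropical part, which is homogeneous in the coordinates, and a part which counts winding about short curves. Our key observation is that the second part is a fixed multiple of the information carried by the coding. It follows that $1/h$ is almost an affine function along rays in the coordinates, so that these rays are very short (Proposition \ref{prop:rescale}). We follow them until a subsurface of bounded size carries the entropy. The rest of the surface is then visited exponentially rarely, and can be deformed at almost no cost.

\subsection*{Comparison to other results:}
The closest earlier work is by Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM}. They bound pressure length using first and second derivatives of lengths, as we do. They show that grafting rays from the Fuchsian locus have finite length. They also show, for $d=3$ and genus at least three, that distinct points of Loftin's larger augmented space (see \cite{LZ}) can give the same point of the completion. The phenomenon behind part (3), that a subsystem of smaller entropy is invisible, appears there and in work of Aougab, Clay and Rieck \cite{ACR} on outer space. Xu \cite{xu} found metric graphs at finite distance in the Teichm\"uller space of a bordered surface. Lejtreger and Lema \cite{LL} study entropy along explicit degenerations in Fock-Goncharov coordinates.

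Our coding is a version of Zhang's coding by binodal edges \cite{zhang}. Section \ref{sec:adapted} refines a length bound of Martone and Zhang \cite{MZ} for their minimal pants decompositions. The comparisons in Section \ref{sec:eq} are modelled on Peierls' argument in statistical mechanics.

\section{Preliminaries}

In this section, we set up coordinates and a coding of geodesics. We write $c$ and $C$ for positive constants which may change from line to line. They depend only on $S$, $d$, $\phi$ and the constants in the hypotheses. We set
$$e_k=k(d-k)\qquad\text{and}\qquad\kappa=\sum_k t_ke_k.$$

\subsection{Coordinates}
A \emph{marking} $\Mc$ is an oriented pants decomposition $\mathcal P$ together with the following data. Each pair of pants is cut into two ideal triangles, with one leaf joining each pair of boundary components. A path crossing a triangle \emph{turns left} if the vertex it cuts off is on its left. We choose the spiralling so that a path which always turns left converges to the boundary. For each $b\in\mathcal P$ we also choose two lifted leaves spiralling towards opposite sides of a lift of $b$. Up to $\Mod(S)$ there are finitely many markings.

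We use the following results of Bonahon-Dreyer \cite{BD} and Fock-Goncharov \cite[Section 9]{FG} (see also \cite{zhang,BG}). Here $\xi$ is the limit map of $\rho$.

\begin{proposition}\label{prop:coords}
\begin{enumerate}
\item The triangle and shear invariants of a pair of pants $P$ form a vector $x_P$. The Jordan projections of the three boundary curves are given by a linear surjection onto $\mathfrak a^3$. The vector $x=(x_P)$ ranges over the convex cone $\Omega$ on which these projections are regular and match across each $b\in\mathcal P$. The fibers of $\rho\mapsto x$ are free orbits of the generalized twist flows.
\item An isolated leaf, crossed with endpoint $p$ on the left and $q$ on the right, has a preferred basis whose $j$th vector spans $\xi^j(p)\cap\xi^{d-j+1}(q)$. The change of basis across a triangle has determinant one. It is upper triangular for a left turn and lower triangular for a right turn.
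\item Each minor of a turn which is not forced to vanish is a non-empty sum of exponentials of linear forms in $x_P$. Each diagonal entry is one such exponential. The bases for the two directions of crossing differ by an antidiagonal matrix whose entries are, up to sign, such exponentials.
\end{enumerate}
\end{proposition}

Let $D_b$ be the diagonal matrix of eigenvalues of $\rho(b)$, in increasing order. Its \emph{roots} $\alpha_j(b)>0$ are the logarithms of the ratios of consecutive entries. Let $\Sigma_b$ be a fixed linear map such that adding $\Sigma_b(v)$ to $x$ adds $v$ to $\log D_b$, changes no other $D_{b'}$, and affects only the pants adjacent to $b$. Set
$$s_P=1+|x_P|,\quad l_b=\sum_j\alpha_j(b),\quad \mu_b=\frac{l_b}{1+l_b},\quad r_b=\sum_j\log^+\frac{\mu_b}{\alpha_j(b)},$$
and let $s_{\min}=\min_Ps_P$.

A geodesic crossing a lift of $b$ makes infinitely many left turns about one endpoint, and then infinitely many right turns about the other. Pick a leaf in each of these two fans. Let $A$ be the product of the two turns after the first leaf, and let $B$ be the product of the two turns before the second. They have the same increasing diagonal part $D$. Let $U$ and $V$ be the unipotent triangular matrices with $AU=UD$ and $VB=DV$. They convert the two bases into eigenbases, so the change of basis between the leaves is $UEV$ with $E$ diagonal. The entries of $E$ are positive, since they vary continuously and are positive on the Fuchsian locus.

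Let $\mathsf h={\rm diag}(2i-d-1)$. For the pair of leaves chosen in the marking, define $z_b\in\mathfrak a$ by $E=\mu_b^{\mathsf h}e^{z_b}$. The twist flows translate $z$, so $(x,z)\in\Omega\times\mathfrak a^{\mathcal P}$ are global analytic coordinates. Moving a leaf along its fan multiplies $E$ by the diagonal part of a turn. Therefore every such change of basis has the form
\begin{equation}\label{eq:cross}
U\,\mu_b^{\mathsf h}\exp(z+n\log D+y)\,V,\qquad n\in\mathbb Z.
\end{equation}
Here $(z,\log D)$ is $(z_b,\log D_b)$ or its image under the opposition involution, and $y$ is one of finitely many linear functions of the adjacent $x_P$. Since $U=\lim A^pD^{-p}$, and similarly for $V$, this matrix is $AMB$ with $M$ totally non-negative.

After applying Dehn twists we may arrange that $z$ is \emph{reduced}, meaning that $|z_b|\le|z_b+n\log D_b|$ for all $n$ and $b$. In that case
\begin{equation}\label{eq:reduced}
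|z_b+n\log D_b|\ge c(|z_b|+|n|l_b)-C.
\end{equation}

\subsection{Coding}
A \emph{junction} of a geodesic is an isolated leaf at which it changes from one kind of turn to the other. The \emph{state} $\sigma$ of a junction records the leaf in $S$, the direction of crossing and the order of the two turns. There are finitely many states, and we write $s(\sigma)=s_P$ if $\sigma$ lies in $P$. The geodesics with a given lifted junction form a box, that is, a product of two disjoint intervals.

The segments between consecutive junctions are the \emph{letters}. A letter $a$ is either a \emph{run} of $n\ge1$ turns about a vertex fixed by a conjugate of some $b\in\mathcal P$, or a \emph{crossing} of some $b$, with matrix \eqref{eq:cross}. We call $n$ its twisting number and $M_a$ its matrix. Let $P$ and $P'$ be the pants adjacent to $b$, with $P$ containing $a$ if $a$ is a run. Define
$$\begin{array}{llll}
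\text{run:}& |a|=s_P+nl_b,& m(a)=\min(n,1/\mu_b),&\|a\|=|a|+\log m(a),\\[2pt]
\text{crossing:}& |a|=s_P+s_{P'}+|z_b|+|n|l_b,& m(a)=1/\mu_b,&\|a\|=|a|+r_b+\log m(a),
\end{array}$$
and let $\Lambda_b=s_P+s_{P'}+|z_b|+r_b$.

A \emph{word} $w=a_1\cdots a_N$ is a sequence of letters with matching states. Every word occurs, and any two states in one pair of pants are joined by a bounded word. Closed geodesics other than multiples of pants curves correspond to closed words. We write $M_w$ for the product of the matrices, and
$$|w|=\sum|a_j|,\quad\|w\|=\sum\|a_j\|,\quad\mm(w)=\sum\log m(a_j),\quad\lgg(w)=\sum\log(2\|a_j\|).$$
We often use that $\lgg(w)\le\epsilon\|w\|+C_\epsilon N$ for every $\epsilon>0$.

We use the same symbol for a matrix and its $k$th exterior power. The indices of the latter are $k$-element sets, which we call \emph{lanes}. They are ordered componentwise, with minimum $I_-$ and maximum $I_+$, and a maximal chain has $e_k$ steps.

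Suppose that $T$ and $T'$ are the turns before and after a junction. A covector $\zeta T$ or a vector $T'\zeta$, with $\zeta\ge0$ non-zero, is \emph{admissible} there. The flags at the endpoints of a geodesic give an admissible covector and vector at each of its junctions. For tuples of these, set $[\xi^*,\xi]=\sum_kt_k\log(\xi_k^*\xi_k)$.

If $w$ is a word from $\sigma$ to $\sigma'$, let $T$ be the turn before it and $T'$ the turn after it. Let $Z_k(w)$ be the sum of the entries of the $k$th exterior power of $TM_wT'$, and set $\ell(w)=\sum t_k\log Z_k(w)$. The product of the two turns at a junction has all minors in $[e^{-Cs(\sigma)},e^{Cs(\sigma)}]$. So, for admissible unit vectors,
\begin{equation}\label{eq:add}
\begin{split}
[\xi^*,M_w\xi]&=\ell(w)+O(s(\sigma)+s(\sigma')),\\
\ell(ww')&=\ell(w)+\ell(w')+O(s(\sigma')).
\end{split}
\end{equation}
If $\gamma$ is a closed word, $\ell(\gamma)$ will denote the length $\lim\ell(\gamma^p)/p$ of its closed geodesic.

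\section{Tropical approximation of lengths}

In this section, we expand the entries of $M_a$ into positive terms and compare their sum with the largest one.

For a run, the Cauchy-Binet formula writes each entry as a sum of \emph{terms} $W_t=e^\omega$, one for each path through the lanes and each choice of exponentials. A path changes lane at most $e_k$ times, so there are at most $Cn^{e_k}$ terms. Moreover $\omega=\omega_0(x)+\sum n_j\alpha_j(b)$, where $|n_j|\le Cn$ and $\omega_0$ is one of finitely many linear forms in $x_P$. We set $\wh W_t=W_t$.

For a crossing, solving $AU=UD$ gives
$$U_{IK}=\sum_{I=K_0<\dots<K_p=K}\ \prod_{i<p}\frac{A_{K_iK_{i+1}}}{D_K-D_{K_i}},$$
and there is a similar formula for $V_{KJ}$. So each entry is a sum of at most $C$ terms
$$W_t=\mu_b^{j-e_k}\wh W_t,\qquad \wh W_t=e^{\omega}\prod_i\mu_bq(\beta_i),\qquad q(\beta)=\frac1{1-e^{-\beta}}.$$
Here $\omega=\omega_0(x)+\sum_{i\in K}(z+n\log D)_i$, and each $\beta_i$ is a non-empty sum of boundedly many roots of $b$. The integer $j$ is non-negative, and it vanishes when both chains are maximal chains from $I_-$ to $K$. Notice that $c\le\mu_bq(\beta_i)\le Ce^{r_b}$.

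Let $\wh M_a$ be the matrix whose entries are the largest corresponding $\wh W_t$. Define $\wh\ell(w)$ like $\ell(w)$, but with $Z_k(w)$ replaced by the largest product $\prod\wh W_{t_j}$ along a path through $TM_wT'$. For closed words we again pass to the limit over powers.

If $l_b$ is bounded and a run about $b$ has $n\ge d^2$ turns, then a largest term spends its spare turns in the higher of the two end lanes. So
\begin{equation}\label{eq:longrun}
\log(\wh M_a)_{IJ}=\tfrac n2\log D_{\max(I,J)}+\omega_{IJ}(x)+O(1)
\end{equation}
for the non-zero entries. Here $\omega_{IJ}$ is a maximum of linear forms which depends on $n$ only through its parity.

\begin{lemma}\label{lem:super}
If $M$ is totally non-negative, $I\le I'$ and $J\le J'$, then $M_{IJ}M_{I'J'}\ge M_{IJ'}M_{I'J}$.
\end{lemma}

\begin{proof}
By density we may assume that $M$ is totally positive. If $I<I'$ and $J<J'$ are single steps, then by the Desnanot-Jacobi identity the difference of the two sides is $M_{I\cap I',J\cap J'}M_{I\cup I',J\cup J'}$. The general case follows by multiplying these inequalities.
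\end{proof}

\begin{lemma}\label{lem:terms}
If $a$ is a letter and $\xi^*$ and $\xi$ are admissible at its two ends, then
$$\xi^*\wh M_a\xi\le Cm(a)^{-e_k}\,\xi^*M_a\xi\qquad\text{and}\qquad\sum_tW_t/\wh W_t\le C|a|^Cm(a)^{e_k}.$$
\end{lemma}

\begin{proof}
The second bound follows by counting terms, since $n\le m(a)(1+nl_b)$ for a run. The first is clear when $m(a)$ is bounded, so suppose that $m(a)$ is large and hence that $l_b<1$.

Suppose first that $a$ is a left run. Its turns alternate between two matrices $L_1$ and $L_2$, and we set $A=L_1L_2$. Rescaling the bases by positive diagonal matrices does not change the products $\xi^*_I\wh W_t\xi_J$. We rescale so that $L_1$ is unipotent and $A_{i,i+1}=1$ for all $i$. The diagonal entries of $A$ are comparable to $1$, and $A_{il}A_{jj}\le A_{ij}A_{jl}$ for $i<j<l$. So all minors of $A$, $L_1$ and $L_2$ are bounded, and $A_{KK'}\asymp1$ whenever $K<K'$ is a single step.

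We claim that
\begin{equation}\label{eq:corner}
\xi_I^*\le C\xi^*_{I_-}\qquad\text{and}\qquad\xi_J\le C\xi_{I_+}.
\end{equation}
Write $\xi^*=\zeta T$. Lemma \ref{lem:super} gives $\xi_I^*/\xi^*_{I_-}\le T_{I_+I}/T_{I_+I_-}$. The right turn $T$ crosses the same triangle as the left turn $L_2$ which would extend the run backwards. Row $I_+$ of $T$ and row $I_-$ of $L_2$ are proportional, since both are given by the wedge product with $\xi^{d-k}$ of the third vertex of that triangle. So the ratio is bounded. The second inequality is proved in the same way, using columns.

Every term is at most $CD_{I_+}^{n/2}$. Placing $e_k$ single steps among the first $m(a)$ turns gives $(M_a)_{I_-I_+}\ge c\,m(a)^{e_k}D_{I_+}^{n/2}$, because $m(a)l_b\le C$. Together with \eqref{eq:corner}, this proves the bound. Right runs are symmetric.

If $a$ is a crossing, normalize each fan as above. Then $\xi_I^*\le C\xi_{I_-}^*$ and $\xi_J\le C\xi_{I_-}$. Given a term, refine both of its chains to maximal chains from $I_-$ to $K$. The old factors $\mu_bq(\beta_i)$ persist and the new ones are at least $c$. So there is a term for the refined chains for which $\xi^*_I\wh W_t\xi_J$ is smaller by at most a bounded factor. For that term $W_t=m(a)^{e_k}\wh W_t$.
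\end{proof}

\begin{proposition}\label{prop:trop}
For every word or closed word $w$, we have $\wh\ell(w)\ge0$ and
\begin{equation}\label{eq:trop}
-CN\le\ell(w)-\wh\ell(w)-\kappa\,\mm(w)\le C\sum\log(2|a_j|).
\end{equation}
Moreover, if $a$ is a letter from $\sigma$ to $\sigma'$, then
\begin{equation}\label{eq:letter}
c\,g(a)-C(s(\sigma)+s(\sigma'))\le\ell(a)-\kappa\log m(a)\le C(\|a\|-\log m(a)),
\end{equation}
where $g(a)=nl_b$ for a run and $g(a)=|z+n\log D|+r_b$ for a crossing.
\end{proposition}

\begin{proof}
The paths which never change lane have weights with product $1$, so $\wh\ell\ge0$. The upper bound in \eqref{eq:trop} follows from the second part of Lemma \ref{lem:terms}.

For the lower bound, replace $M_{a_j}$ by $\wh M_{a_j}$ one letter at a time, from left to right, using the first part of that lemma. We must check that the covector on the left stays within a bounded factor of an admissible one. This holds because $\wh M_a$ is comparable, entry by entry, to a non-negative matrix times the last turn of $a$. That is clear for runs, and for crossings with $l_b\ge1$. For other crossings $\wh M_a\asymp\wh M_aB$, since a chain may be extended by a step and $\mu_bq\ge c$.

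Finally, \eqref{eq:letter} follows from \eqref{eq:trop} and the form of the terms. For its lower bound, use the paths which never change lane and the paths with one single step, which carry a factor $\mu_bq(\alpha_j)$.
\end{proof}

Fix $k$ and a word $w$. The \emph{Gibbs distribution} gives a path $(t_j)$ of terms through $TM_wT'$ the probability $\prod W_{t_j}/Z_k(w)$. It is a Markov chain, and we denote its expectation by $\langle\cdot\rangle$. We treat $T$ and $T'$ as two extra letters with $m=1$.

\begin{lemma}\label{lem:gibbs}
There are functions $\chi_j$ of $t_j$, with $\langle\chi_j^2\rangle^{1/2}\le C\log(2|a_j|)$, such that
$$\sum_j\log\wh W_{t_j}=\log Z_k(w)-e_k\mm(w)+\sum_j\chi_j.$$
\end{lemma}

\begin{proof}
Let $\xi_j^*$ and $\xi_{j+1}$ be the partial products before and after the $j$th letter. Let $I_j$ be the lane entering that letter, and let $p(I_j)$ be its probability. Set
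$$Y_j=\log\Big(m(a_j)^{e_k}\,\xi_j^*(I_j)\,\wh W_{t_j}\,\xi_{j+1}(I_{j+1})/Z_k(w)\Big).$$
By Lemma \ref{lem:terms}, $Y_j\le C$ and $\langle e^{-Y_j}\rangle\le C|a_j|^C$. So $Y_j$ obeys the required bound. So does $\log p(I_j)$, as there are boundedly many lanes. The identity holds by telescoping, with $\chi_j=Y_j-\log p(I_j)$, except that $\chi_j=Y_j$ for the initial turn.
\end{proof}

\section{Adapted markings}\label{sec:adapted}

In this section, we show that each representation has a marking in which lengths can be read off from the coding.

\begin{definition}
A marking is \emph{$c_0$-adapted} to $\rho$ if $\ell(\gamma)\ge c_0|\gamma|$ for every closed word $\gamma$. It is \emph{adapted} to a family of representations if one $c_0>0$ works for all of them.
\end{definition}

\begin{lemma}\label{lem:crit}
\begin{enumerate}
\item If $\ell(\gamma)\ge c|\gamma|-CN$ for all closed words, then the marking is adapted.
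\item If the marking is adapted, then $\ell(\gamma)\asymp\|\gamma\|$.
\item If \eqref{eq:reduced} holds and $\ell(\gamma)\ge c\sum s(\sigma_j)$, summed over the junctions of $\gamma$, then the marking is adapted. The second condition holds whenever $x$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
At a junction with $s(\sigma)\le B$, the product of the two turns contracts the Hilbert metric of the positive cone by a definite factor. By the Birkhoff-Hopf theorem, the logarithm of the ratio of the top two eigenvalues is at least $c_B$ times the number of such junctions. The same bound therefore holds for $\ell(\gamma)$.

In (1), the letters with $|a|$ large absorb their share of $CN$, and we have just bounded the number of the others by $C\ell(\gamma)$. Parts (2) and (3) follow by adding a small multiple of the lower bound given by \eqref{eq:add} and \eqref{eq:letter} to the assumed one.
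\end{proof}

By \cite{MZ}, there is a non-atomic geodesic current $\mathcal L$ whose intersection numbers with closed curves are comparable to $\ell_\rho$. Up to normalization, the mass of the box of geodesics crossing two given leaves is $\sum_k\mathsf b_k(M)$. Here $M$ is the change of basis between the leaves and
$$\mathsf b_k(M)=\log\frac{M_{I_-I_-}M_{I_+I_+}}{M_{I_-I_+}M_{I_+I_-}}\ge0.$$
Fix an auxiliary hyperbolic metric. The $\mathcal L$-length of a piecewise geodesic path is the mass of the geodesics crossing it, counted with multiplicity. It is additive and varies continuously with the endpoints, and closed geodesics minimize it. For the rest of this section, length means $\mathcal L$-length.

If a closed geodesic $\delta$ fills a subsurface, then its image contains a spine of that subsurface (punctured once, if it is $S$). There are finitely many types of spine. So the boundary curves have length at most $C$ times that of $\delta$. The same holds for a figure-eight curve if the subsurface is a pair of pants, and for some non-peripheral simple curve if it is not. We refer to this as \emph{surgery}.

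\begin{lemma}\label{lem:proper}
Every non-peripheral closed geodesic in $P$ has length at least $cs_P$.
\end{lemma}

\begin{proof}
By surgery it suffices to treat a figure-eight $\theta$. By the proof of Lemma \ref{lem:crit}, we may assume that $|x_P|$ is large. The logarithm of the trace of $\rho(\theta)$ is within a constant of a maximum $F(x_P)$ of linear forms. So it suffices to show that $F(v)>0$ for each $v\neq0$ in the closed cone of possible values of $x_P$.

If $F(v)\le0$, then $\theta$ has bounded length along a ray $x_P+tv$. By surgery, so do the boundary curves, and hence $v$ does not change their Jordan projections. Moving the other pants along similar rays gives an internal sequence in the sense of Zhang. He proved \cite[Theorem 1.1]{zhang} that along such a sequence every curve which is not a multiple of a pants curve has length tending to infinity. This is a contradiction.
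\end{proof}

\begin{proposition}\label{prop:adapted}
There is $c_0>0$ such that every $\rho\in\Hc_d(S)$ has a $c_0$-adapted marking.
\end{proposition}

\begin{proof}
Choose each pants curve to be a shortest simple closed geodesic disjoint from the previous ones, and make $z$ reduced. By Lemma \ref{lem:crit}, it suffices to show that a closed geodesic $\gamma$ has at most $C\ell(\gamma)/s_P$ junctions in $P$.

Given a small $\epsilon>0$, choose $r\in[\epsilon^{|\mathcal P|+1}s_P,s_P]$ so that no pants curve has length in $[\epsilon r,r)$. Cut $S$ along the pants curves of length less than $r$, and let $Y$ be the piece containing $P$. Every non-peripheral closed geodesic in $Y$ has length at least $c_1r$, where $c_1$ is independent of $\epsilon$. This follows from Lemma \ref{lem:proper} if $Y=P$, and otherwise from surgery and the choice of $\mathcal P$. We fix $\epsilon=c_1/10$.

If $g,g'\in\pi_1(Y)$ do not commute, then one of $g$, $g'$, $gg'$ and $g^{-1}g'$ is non-peripheral, since the convex core of $\langle g,g'\rangle$ has at most three boundary components. Hence the loops in $Y$ at a given point with length less than $c_1r/2$ lie in one peripheral cyclic group. In particular, each arc of $\gamma\cap Y$ has length at least $\epsilon r$. So we can cut $\gamma\cap Y$ into at most $C\ell(\gamma)/r$ pieces of length at most $\epsilon r$.

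Let $\theta$ be a bounded closed word in $P$ which visits every state of $P$. Its length is at most $Cs_P$, so we can cut it into at most $C$ pieces of length at most $\epsilon r$. At each junction of $\gamma$ in $P$, a lift of $\theta$ makes the opposite pair of turns. This lift crosses the lift of $\gamma$ and shares no other leaf with it. So it remains to bound the number of intersections between a piece of $\gamma$ and a piece of $\theta$.

Two such intersections bound a loop of length at most $2\epsilon r$. So all of them come from lifts $g^j\tilde\theta$, for one boundary element $g$ of $Y$. Each of these lifts cuts off an interval of the circle which misses the fixed points of $g$ and contains an endpoint of $\tilde\gamma$. There are finitely many topological types of $(Y,\theta)$, so these intervals have bounded overlap. Hence there are boundedly many of them.
\end{proof}

\section{Basic properties of equilibrium states}\label{sec:eq}

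In this section, we obtain estimates for the equilibrium state which depend only on the constant $c_0$. We assume that the marking is adapted to $\rho$, and write $h=h(\rho)$.

By Sambarino \cite{sambarino}, the equilibrium current is ergodic, has full support, and has the form $e^{-h[\xi^*,\xi]}d\bar\nu\,d\nu$. Here $\xi^*$ and $\xi$ are unit representatives of the flags at the endpoints, and $\bar\nu$ and $\nu$ are non-atomic conformal measures of dimension $h$. Restricting to the junction boxes and normalizing gives a stationary probability measure $\Pf$ on bi-infinite words, with expectation $\Ef$.

Let $\nu_\sigma$ be the restriction of $\nu$ to the forward interval of $\sigma$, expressed in the basis at $\sigma$. Let $\psi(\sigma)$ be its mass. By conformality, a word $w$ from $\sigma$ to $\sigma'$ has conditional probability
\begin{equation}\label{eq:cond}
\Pf(w\mid\text{past})=\frac{\int e^{-h[\xi^*,M_w\xi]}d\nu_{\sigma'}(\xi)}{\int e^{-h[\xi^*,\xi]}d\nu_\sigma(\xi)}
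=\frac{\psi(\sigma')}{\psi(\sigma)}e^{-h\ell(w)+O(hs(\sigma)+hs(\sigma'))}.
\end{equation}
There is a symmetric formula for conditioning on the future.

Let $\tau(\eta)=\lim\frac1N\Ef[\ell_\eta(a_1\cdots a_N)]$ and $\tau=\tau(\rho)$. Then $I(\rho,\eta)=\tau(\eta)/\tau$ (see \cite{BCLS}). By recurrence and Lemma \ref{lem:crit}, $\tau\asymp\Ef\|a_0\|$. Along a path of representations, set $u=1/h$, and let $\dot\tau$ and $\ddot\tau$ be the derivatives of $\tau(\eta)$ with $\Pf$ held fixed. The definition of $\Pb$ gives
\begin{equation}\label{eq:norm}
\frac{\dot u}u=\frac{\dot\tau}\tau\qquad\text{and}\qquad\Pb(\dot\rho,\dot\rho)=-\frac{\ddot u}u+\frac{\ddot\tau}\tau.
\end{equation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $c/s_{\min}\le h\le C$.
\item $h\ell(\gamma)\ge\mm(\gamma)-CN$ for every closed word, and
$$h\tau=\Ef\log m(a_0)+O(\Ef\log(2\|a_0\|)).$$
\item A word with $N$ letters has probability at most $Ce^{-cN}$, given the past or given the future.
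\item If $a_0$ has twisting number $n$ about $b$, then $\Ef[(|n|l_b/\Lambda_b)^4]\le C$.
\item For every $B$ there is $\epsilon>0$ such that $h\kappa\ge1+\epsilon$ whenever some $P$ with $s_P\le B$ has a boundary curve with $l_b\le\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:cond} to two disjoint bounded loops in $P$. This gives $2e^{-Chs_P}\le1$, which is the lower bound in (1).

By \eqref{eq:cond}, $h\tau$ is the entropy $\Ef[-\log\Pf(a_0\mid\text{past})]$. A direct computation gives
\begin{equation}\label{eq:kraft}
\sum_am(a)^{-1}\|a\|^{-4}\le C.
\end{equation}
Therefore $h\tau\le\Ef\log m(a_0)+C\Ef\log(2\|a_0\|)\le C\tau$, which completes (1).

Lowering the twisting number of $a$ by an even number less than $m(a)$ multiplies each entry of $M_a$ by at most $C$, since $m(a)l_b\le C$ or $m(a)\le2$. For a run, this uses that the square of a turn is at least its diagonal part. So $\Pf(a\mid\text{past})\le C/m(a)$. This gives the lower bound for $h\tau$. Applying it to the letters of $\gamma^p$, and using \eqref{eq:cond}, gives the rest of (2).

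For (3), some state $\sigma$ occurs $p\ge cN$ times in the word. Delete the loop between its first and last occurrences. By \eqref{eq:add} and adaptedness, this lowers $[\xi^*,M_w\xi]$ by at least $(cp-C)s(\sigma)$, for all admissible $\xi^*$ and $\xi$. Now use \eqref{eq:cond} and (1).

For (4), replace $n$ by an integer of the same parity near $\epsilon n$, for a small constant $\epsilon$. This map is boundedly many-to-one. By \eqref{eq:letter}, it lowers $[\xi^*,M_a\xi]$ by at least $c|n|l_b-C\Lambda_b$. Since $h\Lambda_b\ge c$, we get $\Pf(|n|l_b\ge t\Lambda_b)\le Ce^{-ct}$.

For (5), take loops consisting of a run of $2n\le1/l_b$ turns about $b$ followed by a fixed bounded word. They have length at most $\kappa\log n+C_B$. So $\sum_{2n\le1/l_b}n^{-h\kappa}\le C_B$, and (5) follows.
\end{proof}

The inequality in (2) may be close to an equality when winding about short curves carries the entropy. When it is not, large letters are rare.

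\begin{definition}
A family of representations \emph{has a margin} if the marking is adapted, $s_{\min}$ is bounded, and there are $\delta,C>0$ such that $(h-\delta)\ell(\gamma)\ge\mm(\gamma)-CN$ for all closed words.
\end{definition}

By \eqref{eq:trop}, the last condition holds if $h\kappa\ge1+c$. It also holds if $l_b\ge c$ for all $b$.

\begin{lemma}\label{lem:tails}
In a family with a margin, $\Pf(\|a_0\|\ge T)\le Ce^{-cT}$.
\end{lemma}

\begin{proof}
We have $h\ell(\gamma)\ge\mm(\gamma)+2c_1\|\gamma\|-CN$ for some $c_1>0$. Fix a small $\epsilon>0$ and let $T$ be large. Call a state \emph{low} if $s(\sigma)\le\epsilon T$. An \emph{excursion} is a word between consecutive visits to low states. In an excursion with more than one letter, each letter has $\|a\|\ge\epsilon T$. So \eqref{eq:kraft} implies that the sum of $e^{-\mm(w)-c_1\|w\|+CN}$ over all excursions is at most a constant.

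For $T'\ge T$, let $p$ be the probability that an excursion with $\|w\|\ge T'$ begins at time $0$. Those between some pair of low states $\sigma$ and $\sigma'$ have probability at least $cp$. By stationarity, the probabilities of transitions between low states form a circulation on a finite graph. So there is a simple path from $\sigma'$ to $\sigma$ each of whose transitions has probability at least $cp$.

Multiply the bounds given by \eqref{eq:cond} around the resulting cycle. The factors $\psi$ cancel, and the excursions concatenate to closed words with $\|\gamma\|\ge T'$. We obtain $(cp)^C\le Ce^{C\epsilon T-c_1T'}$. So $p\le Ce^{-cT'}$ if $\epsilon$ is small. An excursion has at most $\|w\|$ letters, and summing over $T'$ completes the proof.
\end{proof}

Next we control the fluctuations of the Gibbs distribution. The contraction at a junction may be very weak, so we average over words.

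\begin{lemma}\label{lem:var}
Consider the Gibbs distributions of a representation sufficiently close to $\rho$. If $\chi_j$ is a function of $t_j$ with variance at most $R(a_j)^2$, then
$$\limsup_{N\to\infty}\frac1N\Ef\Big[\Var\sum_j\chi_j\Big]\le C\,\Ef\big[R(a_0)^2\log(2|a_{-1}||a_1|)\big].$$
\end{lemma}

\begin{proof}
For $p\ge4$, let $v=a_2\cdots a_{p-2}$ and let $M=TM_vT'$, where $T$ and $T'$ are the adjacent turns. By Lemma \ref{lem:super}, all the logarithmic cross ratios of entries of $M$ are at most $2\mathsf b_k(M)$. The same then holds for $M_{a_1\cdots a_{p-1}}$. So the joint law of the lanes at the two ends of this word is within a factor $e^{2\mathsf b_k(M)}$ of the product of its marginals. By the Markov property,
$$|\Cov(\chi_0,\chi_p)|\le C\min(1,\mathsf b_k(M))\,\big(R(a_0)^2+R(a_p)^2\big).$$

Fix the past up to and including $a_1$. As $v$ varies, the boxes of geodesics crossing the two end leaves of $M$ are disjoint. They lie in the box of the junction following $a_1$, whose $\mathcal L$-mass is at most $C|a_1|$. So $\sum_v\mathsf b_k(M)\le C|a_1|$. By Lemma \ref{lem:basic}(3), the conditional expectation of $\min(1,\mathsf b_k(M))$ is at most $\min(1,C|a_1|e^{-cp})$. The sum of this over $p$ is at most $C\log(2|a_1|)$. The term containing $R(a_p)^2$ is handled by conditioning on the future.
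\end{proof}

Along a path of representations,
\begin{equation}\label{eq:deriv}
\begin{split}
\partial\log Z_k&=\Big\langle\sum\partial\log W_{t_j}\Big\rangle,\\
\partial^2\log Z_k&=\Big\langle\sum\partial^2\log W_{t_j}\Big\rangle+\Var\Big(\sum\partial\log W_{t_j}\Big).
\end{split}
\end{equation}
Our bounds on these quantities will hold on an interval of parameters, with $\Pf$ fixed. They therefore pass to the limit $N\to\infty$ and give bounds on $\dot\tau$ and $\ddot\tau$. We say that a path has \emph{speed} $R$ if $|\partial\log W_t|+|\partial^2\log W_t|\le R(a)$ for every term of every letter $a$.

\begin{corollary}\label{cor:cheap}
Suppose that a path, parametrized by an interval of length at most $1$, has a margin and has speed $R$, with $\Ef[R(a_0)^4]\le\epsilon\le1$ throughout. Then its length is at most $C\epsilon^{1/8}$.
\end{corollary}

\begin{proof}
By \eqref{eq:deriv} and Lemmas \ref{lem:tails} and \ref{lem:var}, $|\dot\tau|+|\ddot\tau|\le C\epsilon^{1/4}$. By \eqref{eq:norm}, $\Pb(\dot\rho,\dot\rho)\le-\partial(\dot u/u)+\ddot\tau/\tau$ and $|\dot u/u|\le C\epsilon^{1/4}$. Integrate and apply the Cauchy-Schwarz inequality.
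\end{proof}

\section{Rescaling}

In this section, we show that rescaling the coordinates costs little when $\tau$ is large. No margin is needed.

Fix $\lambda_1\in(0,1)$ and a small $\epsilon_0>0$. Given $\rho$, set $\delta_b=\epsilon_0\mu_b/\Lambda_b$, and call a root of $b$ \emph{tiny} if it is less than $\delta_b$. A tiny root contributes its logarithm to the length of a crossing, so it is the logarithm that must be rescaled. For $\lambda\in[\lambda_1,1]$, let $\rho(\lambda)$ have coordinates $(\lambda x+y(\lambda),\lambda z)$. Here $y(\lambda)$ is the sum of vectors in the images of the maps $\Sigma_b$ for which
$$\alpha_j(b)(\lambda)=\begin{cases}\delta_b\,(\alpha_j(b)/\delta_b)^\lambda&\text{if $\alpha_j(b)$ is tiny,}\\ \lambda\alpha_j(b)&\text{otherwise.}\end{cases}$$
The contribution of $b$ to $y$ has $C^2$-norm at most $C\delta_b$. Let $\epsilon_\rho\le\epsilon_0$ be the largest value of $\delta_b/l_b$ over the curves with a tiny root, or zero if there are none.

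\begin{proposition}\label{prop:rescale}
Fix $c_0$ and $\lambda_1$, and let $\epsilon_0$ be sufficiently small. If the marking is $c_0$-adapted to $\rho$, then it is adapted to the path $\rho(\lambda)$, and the following hold with constants independent of $\rho$.
\begin{enumerate}
\item For every closed word $\gamma$,
$$\ell_{\rho(\lambda)}(\gamma)-\kappa\mm(\gamma)=\lambda\big(\ell_\rho(\gamma)-\kappa\mm(\gamma)\big)+O\big(\lgg(\gamma)+\epsilon_\rho|\gamma|\big).$$
\item $|\dot u|\le Cu$. Moreover, if $\varepsilon(\lambda)=\tau(\rho(\lambda))^{-1/2}$, computed with the equilibrium state of $\rho(\lambda)$, then
$$\int_{\lambda'}^{\lambda''}\Pb(\dot\rho,\dot\rho)\,d\lambda\le C\Big(\varepsilon(\lambda')+\varepsilon(\lambda'')+\int_{\lambda'}^{\lambda''}\varepsilon\,d\lambda\Big).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Along the path, $l_b$, $\Lambda_b$, $m(a)$ and $\|a\|$ change by bounded factors, and $\log\mu_b$ has bounded derivatives. We claim that every term of a letter $a$ satisfies
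\begin{equation}\label{eq:homog}
\begin{gathered}
|\lambda\partial\log\wh W_t-\log\wh W_t|+|\partial^2\log\wh W_t|\le R(a),\\
\text{where}\quad R(a)=C'\log(2\|a\|)+C|n|\delta_b.
\end{gathered}
\end{equation}
Only $C'$ depends on $\epsilon_0$, and the second summand is absent if $b$ has no tiny root.

For the exponent $\omega$ this follows from the bound on $y$. Consider a factor $g=\log(\mu_bq(\beta))$. If $\beta$ involves a root which is not tiny, then $\beta\ge\lambda_1\delta_b$ and $|\dot\beta|+|\ddot\beta|\le C\beta$. So $\dot g$ and $\ddot g$ are bounded, and $|g|\le C'\log(2\Lambda_b)$. Otherwise $\beta=\delta_b\sum e^{-\lambda p_i}$, for boundedly many $p_i\ge0$. Writing $p=\min p_i$, we then have
$$g=\log(\mu_b/\delta_b)+\lambda p+O(1),\qquad\dot g=p+O(1),\qquad\ddot g=O(1).$$
This proves \eqref{eq:homog}.

Integrating \eqref{eq:homog} and applying \eqref{eq:trop} gives (1). In particular, $\ell_{\rho(\lambda)}(\gamma)\ge\lambda\ell_\rho(\gamma)-C'\lgg(\gamma)-C\epsilon_0|\gamma|$. So the marking stays adapted if $\epsilon_0$ is small, by Lemma \ref{lem:crit}.

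By Lemma \ref{lem:basic}(4) and Jensen's inequality,
$$\Ef[R(a_0)^4]\le C\Ef\log^4(2\|a_0\|)\le C\tau^{1/2}=C\varepsilon\tau.$$
The derivatives of $\log(W_t/\wh W_t)$ are bounded. So \eqref{eq:homog} and Lemma \ref{lem:gibbs} give
$$\lambda\sum\partial\log W_{t_j}=\log Z_k(w)-e_k\mm(w)+\sum\chi_j',$$
where $\chi_j'$ is a function of $t_j$ with $\langle\chi_j'^2\rangle^{1/2}\le CR(a_j)$. By \eqref{eq:deriv} and Lemma \ref{lem:var},
$$\lambda\dot\tau=\tau-\kappa\,\Ef\log m(a_0)+O(\varepsilon\tau)\qquad\text{and}\qquad\ddot\tau\le C\varepsilon\tau.$$
The first equation shows that $|\dot u|\le Cu$. Lemma \ref{lem:basic}(2) says that $\Ef\log m(a_0)=h\tau+O(\varepsilon\tau)$, and hence
$$\lambda\dot u=u-\kappa+O(\varepsilon u).$$
So $f=(u-\kappa)/\lambda$ satisfies $\dot f=O(\varepsilon u)$ and $\dot u=f+O(\varepsilon u)$. By \eqref{eq:norm}, $u\,\Pb(\dot\rho,\dot\rho)\le-\ddot u+C\varepsilon u$. Since $u$ changes by a bounded factor, integrating gives (2).
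\end{proof}

\section{Compactness of the completion}

In this section, we prove Theorem \ref{thm:compact}. We begin with the case of bounded coordinates. Fix $x_0\in\Omega$.

\begin{lemma}\label{lem:closure}
For any marking, the map from $\Omega\times\mathfrak a^{\mathcal P}$ to $\Hc_d(S)$ extends to a continuous map from $\overline\Omega\times\mathfrak a^{\mathcal P}$ to $\overline{\Hc}_d(S)$.
\end{lemma}

\begin{proof}
A small neighborhood of a point of $\overline\Omega\times\mathfrak a^{\mathcal P}$ has a margin. Indeed, the marking is adapted by Lemma \ref{lem:crit}(3), and either all $l_b$ are bounded below or Lemma \ref{lem:basic}(5) applies.

Consider a line segment in this neighborhood, of Euclidean length $O(t)$, on which all roots are at least $ct$. We have $|n|\le e^{C\|a\|}$ for every letter, and $1/\alpha_j(b)\le e^{C\|a\|}$ for every crossing of $b$. So the segment has speed
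\begin{equation}\label{eq:speed}
R(a)=C\min\big(\|a\|,\,te^{C\|a\|}\big).
\end{equation}
By Lemma \ref{lem:tails} and Corollary \ref{cor:cheap}, its length is at most $Ct^c$. Summing over dyadic intervals, the path from $(x,z)$ to $(x+tx_0,z)$ has length at most $Ct^c$. If two points are at Euclidean distance $t$, then their translates by $tx_0$ are joined by a segment as above. So the map is H\"older near the given point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Call a sequence \emph{good} if, for every $\epsilon>0$, it has a subsequence whose image in $\Hc_d(S)/\Mod(S)$ has diameter less than $\epsilon$. It suffices to show that every sequence is good. Notice that a sequence is good if, for every $\epsilon$, some subsequence lies within $\epsilon$ of a good sequence.

Give $\rho$ the marking of Proposition \ref{prop:adapted}. Since $\tau\ge cs_{\min}$, Proposition \ref{prop:rescale} shows that $\rho(\lambda_1)$ is within $Cs_{\min}^{-1/4}$ of $\rho$. It has a figure-eight of length at most $C_1(1+\lambda_1s_{\min})$, where $C_1$ is independent of $\lambda_1$. This curve has a junction in every marking. So, for a suitable fixed $\lambda_1$, the marking which Proposition \ref{prop:adapted} assigns to $\rho(\lambda_1)$ has at most half the value of $s_{\min}$, provided that value was large. Iterating, every $\rho$ is within $CB^{-1/4}$ of a representation which has a $c_0$-adapted marking with $s_{\min}\le B$.

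We may therefore consider a sequence $\rho_i$ to which one marking is adapted, and for which $s_{\min}$ is bounded. We pass to a subsequence so that each of $s_P$, $l_b$, $|z_b|$ and $r_b$ converges in $[0,\infty]$, and so that the bounded coordinates converge. We argue by induction on the number of the quantities $s_P$, $l_b$ and $|z_b|$ which tend to infinity. If there are none, Lemma \ref{lem:closure} applies.

Call $P$ \emph{bounded} if $s_P$ is bounded. Call a letter \emph{small} if it is a run in a bounded pair of pants, or a crossing with $\Lambda_b$ bounded. For the other letters, $\|a\|\to\infty$ uniformly. If a bounded pair of pants has a boundary curve with $l_b\to0$, then $h\kappa\ge1+c$ by Lemma \ref{lem:basic}(5), and we go directly to Step 3. So suppose that this is not the case.

\medskip\noindent
{\bf Step 1: Rescaling to obtain a margin.}
By Lemma \ref{lem:basic}(5), we can choose $\lambda_1$ so that $h\kappa\ge1+c$ at $\rho_i(\lambda_1)$. Choose $\epsilon_0$ so small that curves with $\Lambda_b$ bounded have no tiny root. Then $\epsilon_{\rho_i}\to0$. After passing to a subsequence, $1/h(\rho_i(\lambda))$ converges uniformly to a function $u(\lambda)$. Let $f=(u-\kappa)/\lambda$, so that $f(\lambda_1)<0$.

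The matrices of the small letters converge to those given by $\lambda$ times the limiting coordinates. Let $h_0(\lambda)$ be the entropy of this limiting system. That is, $h_0$ is the value of $t$ at which $\sum e^{-t\ell(w)}$, summed over words of $N$ small letters, has exponential growth rate zero.

We first claim that $1/u(\lambda)\ge h_0(\lambda)$, and that $\tau\to\infty$ along $\rho_i(\lambda)$ if the inequality is strict. States joined by small letters are joined by bounded words in both directions, so they have comparable values of $\psi$, by \eqref{eq:cond}. Hence, given the past, the probability that the next $N$ letters are small is comparable to the sum of $e^{-h\ell(w)}$ over such words. For fixed $N$ this sum converges as $i\to\infty$, by dominated convergence. It is bounded independently of $N$, which gives the inequality. If the inequality is strict, the probability is less than $1/2$ for some fixed $N$. Then letters which are not small have frequency at least $1/2N$, so $\tau\to\infty$.

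We next claim that $\rho_i(\lambda)$ has a margin unless $f(\lambda)=\max f\ge0$. If it has no margin, then along a subsequence there are closed words $\gamma_i$ with
$$N(\gamma_i)=o(\ell(\gamma_i))\qquad\text{and}\qquad\mm(\gamma_i)\ge(h-o(1))\ell(\gamma_i)$$
at $\rho_i(\lambda)$. By concavity, $\lgg(\gamma_i)=o(\ell(\gamma_i))$. So Proposition \ref{prop:rescale}(1) and \eqref{eq:trop} provide $E\ge0$ such that, along a further subsequence,
$$\ell_{\rho_i(\lambda')}(\gamma_i)/\mm(\gamma_i)\to\kappa+\lambda'E\quad\text{for all }\lambda'\in[\lambda_1,1].$$
Lemma \ref{lem:basic}(2) gives $f(\lambda')\le E$, while the choice of $\gamma_i$ gives $f(\lambda)\ge E$. This proves the claim.

If $\rho_i$ has no margin, let $[\lambda_2,1]$ be the maximal interval on which $f=\max f\ge0$. Then $\lambda_2>\lambda_1$. The entropy $h_0$ is the maximum of the entropies of the irreducible components of the small system. Each of these is analytic in $\lambda>0$, by Lemma \ref{lem:analytic} in the appendix. Each exceeds $1/\kappa$ for small $\lambda$, by the proof of Lemma \ref{lem:basic}(5). So $1/h_0(\lambda)=\kappa+\lambda\max f$ has only finitely many solutions in $[\lambda_2,1]$.

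At all other points of this interval $\tau\to\infty$, by the first claim. By Proposition \ref{prop:rescale}(2), the energy tends to zero on each closed subinterval which avoids the finitely many solutions. The total energy over $[\lambda_1,1]$ is bounded, so short intervals have uniformly small length. Hence the length over $[\lambda_2,1]$ tends to zero, and there are values of $\lambda$ just below $\lambda_2$ at which we have a margin.

So, after moving an arbitrarily small distance, we may assume that $\rho_i$ has a margin. Then $\tau$ is bounded, by Lemma \ref{lem:tails}, so $h(\rho_i)\to h_0$. The remaining steps do not change the small letters, so $h\ge h_0-o(1)$ throughout them. If $h_0\kappa>1$, we go to Step 3.

\medskip\noindent
{\bf Step 2: Opening the short curves.}
Suppose that $h_0\kappa\le1$ and $l_b\to0$. The pants adjacent to $b$ are unbounded. Consider the path
$$\big(x+(e^t-1)\Sigma_b(\log D_b),\ z\big),\qquad0\le t\le L=\log(1/l_b).$$
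The margin and \eqref{eq:trop} provide $h'<h_0$ such that, at $t=0$, every closed word satisfies
\begin{equation}\label{eq:tropmargin}
h'\,\wh\ell_0(\gamma')\ge(1-h'\kappa)\,\mm(\gamma')+c\|\gamma'\|-CN.
\end{equation}

Given a closed word $\gamma$ at time $t$, form $\gamma'$ by multiplying its twisting numbers about $b$ by $e^t$. We round so as to preserve parity, and we leave runs with fewer than $d^2$ turns unchanged. Then $n\log D_b$, $x$ and $\log(\mu_bq(\beta))$ all differ by bounded amounts between $\gamma$ at time $t$ and $\gamma'$ at time $0$. So \eqref{eq:longrun} gives $\wh\ell_t(\gamma)\ge\wh\ell_0(\gamma')-CN$. Also $\mm(\gamma')\ge\mm(\gamma)-CN$ and $|\gamma'|\ge|\gamma|-CN$. By \eqref{eq:trop} and \eqref{eq:tropmargin},
$$h'\ell_t(\gamma)\ge\mm(\gamma)+c|\gamma|-CN.$$
So the path has a margin.

Let $s$ be the smaller value of $s_P$ for the pants adjacent to $b$. Applying \eqref{eq:tropmargin} to a loop with a run of about $1/l_b$ turns gives $L\le Cs$. The path has speed $C|a|$, and it changes only letters with $\|a\|\ge cs$. By Lemma \ref{lem:tails} and Corollary \ref{cor:cheap}, its length is at most $C(L+1)e^{-cs}$, which tends to $0$. Treating the curves one at a time, we may assume that $l_b\ge c$ for all $b$.

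\medskip\noindent
{\bf Step 3: Shrinking the unbounded coordinates.}
Write $(x,z)=(x',z')+(x'',z'')$, with $(x',z')$ bounded, as follows. On a bounded pair of pants, $x'=x$. On the others, $x'=\sum\Sigma_b(\log D_b)$, summed over the curves with $l_b$ bounded. Let $z_b'=z_b$ if $z_b$ is bounded, and $z'_b=0$ otherwise. Let $Q\to\infty$ be the smallest of the unbounded quantities. Fix a large $T$, and consider the path
$$(x',z')+\lambda(x'',z''),\qquad T/Q\le\lambda\le1.$$

Given a closed word $\gamma$ at $\lambda$, form $\gamma'$ by dividing by $\lambda$ its twisting numbers about the curves with $l_b$ bounded, with the same conventions as in Step 2. The factors $\mu_bq(\beta)$ are bounded below, and they decrease by at most a bounded factor as $\lambda$ decreases. So \eqref{eq:longrun} gives $\wh\ell_\lambda(\gamma)\ge\lambda\wh\ell_1(\gamma')-CN$. We also have $\lambda\mm(\gamma')\le\mm(\gamma)+CN$ and $\lambda|\gamma'|\ge|\gamma|-CN$. By \eqref{eq:trop},
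$$\ell_\lambda(\gamma)\ge\lambda\ell_1(\gamma')-C\lambda\lgg(\gamma')-CN\ge c|\gamma|-CN.$$
So the marking stays adapted. Along the path, either $h\kappa\ge1+c$ or all $l_b\ge c$. Hence the path has a margin, with constants independent of $T$.

In the parameter $\log\lambda$ the path has speed $C|a|$, and it changes only letters with $\|a\|\ge c\lambda Q$. Summing Corollary \ref{cor:cheap} over dyadic intervals, its length is at most $Ce^{-cT}$. At its endpoint one more of our quantities is bounded, so the endpoints form a good sequence by induction. Since $T$ is arbitrary, $\rho_i$ is good.
\end{proof}

\section{The augmented Hitchin component}

In this section, we prove Theorem \ref{thm:aug}. Let $\phi=\omega_1$, let $\Cc\ne\emptyset$, and choose a marking with $\Cc\subset\mathcal P$.

The limit map of a cusped Hitchin representation defines coordinates $x\in\overline\Omega$ and $z_b$, for $b\notin\Cc$. The roots of the curves in $\Cc$ vanish, and the other roots are positive. Conversely, such coordinates define representations with a positive equivariant map on the vertices and unipotent boundary holonomy. These are Hitchin, by \cite[Theorem 9.2]{CZZ}. A parabolic element fixes a unique flag \cite[Theorem 1.4]{CZZ}, so the flags at the vertices vary continuously. Hence convergence to $\rho_\infty\in\Hc_d(S-\Cc)$ is convergence of these coordinates.

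Let $\Uc_\delta\subset\Hc_d(S)$ be the set on which these coordinates are within $\delta$ of those of $\rho_\infty$. The coordinates $z_b$ with $b\in\Cc$ are unconstrained, but we may make them reduced by Dehn twists. Then, for small $\delta$, Lemmas \ref{lem:crit}(3) and \ref{lem:basic}(5) show that $\Uc_\delta$ has a margin and that $h\kappa\ge1+c$ on it.

\begin{proof}[Proof of Theorem \ref{thm:aug}(1)]
It suffices to show that the diameter of $\Uc_\delta$ tends to $0$ with $\delta$. Write $\rho\in\Uc_\delta$ as $F\rho'$, where $F$ is a multitwist about $\Cc$ and $\rho'$ is reduced along $\Cc$. Starting at $\rho'$, multiply $\log D_b$ by $e^{-t}$ for all $b\in\Cc$, using $\Sigma_b$ and keeping $z$ fixed. Inequality \eqref{eq:reduced} persists, so this path has a margin. Its speed is given by \eqref{eq:speed}, with $\delta e^{-t}$ in place of $t$. So its total length is at most $C\delta^c$.

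The image of this path under $F$ starts at $\rho$. Its coordinates converge to a point $(x^\circ,z^\circ)$ with $\log D_b=0$ for all $b\in\Cc$. We claim that the corresponding point of $\overline{\Hc}_d(S)$ does not depend on $z_b^\circ$ for $b\in\Cc$. Indeed, at $x^\circ+\epsilon x_0$, moving $z_b$ along a fixed segment changes only crossings with $\|a\|\ge\log(1/\epsilon)-C$. By Corollary \ref{cor:cheap}, the length of this path tends to $0$ with $\epsilon$. So we may take $z_b^\circ=0$ for $b\in\Cc$, and Lemma \ref{lem:closure} completes the proof.
\end{proof}

For the remaining parts we need to know that the equilibrium states converge. Parametrize the admissible vectors $T'\zeta$ at each state by $\zeta$ in the standard simplex. On Lipschitz functions on these simplices, consider the transfer operator
$$(\mathcal T_{\rho,t}f)(\xi)=\sum_a\big(\|M_a\xi\|/\|\xi\|\big)^{-t}f(M_a\xi),$$
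where the sum is over letters ending at the state of $\xi$. It has leading eigenvalue $1$ when $t=h(\rho)$, and then it determines $\Pf$.

Since $x$ is bounded, words with $N$ letters contract the simplices by $Ce^{-cN}$ and have bounded distortion. So these operators satisfy a uniform Doeblin-Fortet inequality. By \eqref{eq:letter}, the weight of $a$ is at most $Cm(a)^{-t\kappa}e^{-c|a|}$. So, when $t\kappa>1$, the sums have uniformly small tails as $\rho\to\rho_\infty$, and the crossings of $\Cc$ have total weight tending to $0$. Therefore $\mathcal T_{\rho,t}$ converges, as an operator from Lipschitz to continuous functions, to the direct sum of the operators of the components of $S-\Cc$.

Suppose that one component $Y$ has strictly larger entropy than all the others. Then the limiting operator has a simple isolated leading eigenvalue. By the stability theorem of Keller and Liverani \cite{KL}, the leading eigenvalues, eigenprojections and reduced resolvents converge, and the resolvents are uniformly bounded. So $h$, $\tau$ and $\Pf$ converge to the corresponding objects for $\rho_\infty|_Y$.

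\begin{proof}[Proof of Theorem \ref{thm:aug}(3)]
Take a short segment in the stratum which is constant on $Y$, and translate it by $\epsilon x_0$. The translate has speed $C|a|$, and it changes only letters which are not contained in $Y$. Their frequency tends to $0$ with $\epsilon$. By Lemma \ref{lem:tails} and Corollary \ref{cor:cheap}, so does the length.

Such segments exist in every stratum with $S-\Cc$ disconnected. Indeed, each factor has positive dimension since $d\ge3$. Moreover, a Fuchsian component has strictly larger entropy than a non-Fuchsian one \cite{CZZ2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aug}(2)]
Now $Y=S-\Cc$. Call a function \emph{simple} if it is a finite linear combination of indicator functions of words in $Y$. In this proof, $\Var$ and $\Cov$ denote the asymptotic variance and covariance for the shift.

If $\chi$ depends on $N$ letters, then by bounded distortion the $N$th power of the normalized transfer operator maps it to a function of Lipschitz norm at most $C\|\chi\|_{L^1}$. The resolvent bound then gives
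\begin{equation}\label{eq:varbound}
\Var(\chi)\le CN\|\chi\|_{L^2}^2\quad\text{on }\Uc_\delta.
\end{equation}
If $\chi$ is simple, then $\Var(\chi)$ converges as $\rho\to\rho_\infty$.

Let $g=\log(\|M_{a_1}\xi\|/\|\xi\|)$, where $\xi$ is the limit vector of $a_2a_3\cdots$. Along a path of representations, set $G=\partial(hg)$. The standard formulas for the derivatives of pressure \cite{MU} give
$$\Pb(\dot\rho,\dot\rho)=\frac{\Var(G)}{h\tau}\qquad\text{and}\qquad\partial\,\Ef[\chi]=-\Cov(\chi,G).$$
The first formula also gives the pressure metric of \cite{BCKM2} on the stratum. This is because their intersection is determined by the Manhattan curve, which does not depend on the coding. For simple $\chi$ we obtain
\begin{equation}\label{eq:lip}
|\partial\,\Ef[\chi]|^2\le h\tau\Var(\chi)\,\Pb(\dot\rho,\dot\rho),
\end{equation}
in every direction. So $\Ef[\chi]$ is Lipschitz along paths in $\Uc_\delta$. Also, by \eqref{eq:cond}, a closed word $\gamma$ in $Y$ satisfies
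\begin{equation}\label{eq:recover}
\log\Pf(\gamma^p)=-ph\ell(\gamma)+O(1)\quad\text{on }\Uc_\delta.
\end{equation}

We claim that, for small $\delta$, the frontier of $\Uc_\delta$ is at positive distance from $\iota(\rho_\infty)$. If not, then by \eqref{eq:lip} there are $\rho_i$ in the frontier for which $\Ef[\chi]$ converges to its value at $\rho_\infty$, for every simple $\chi$. Pass to a subsequence so that the entropies converge, and so that the coordinates in $Y$ converge to those of a representation $\eta$ of $\pi_1(Y)$. By \eqref{eq:recover}, $\ell_\eta$ is a constant multiple of $\ell_{\rho_\infty}$.

Consider a closed word with a run of $n$ turns about $b\in\Cc$. By \eqref{eq:trop}, its length grows linearly in $n$ if $l_b>0$, and like $\kappa\log n$ if $l_b=0$. So $\eta$ lies in the stratum and has the same lengths as $\rho_\infty$. By \cite[Theorem 1.2]{BCLS}, the two representations are conjugate on every Schottky subgroup. Applying this to high powers of two fixed elements and an arbitrary third one gives a single matrix which matches the attracting lines of all hyperbolic elements. Hence $\eta$ and $\rho_\infty$ are conjugate. This is impossible, as $\eta$ has coordinates at distance $\delta$ from those of $\rho_\infty$.

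The claim and part (1) show that a sequence converges to $\iota(\rho_\infty)$ exactly when it converges to $\rho_\infty$. A sequence has at most one limit in $\Hc_d^{\rm aug}(S)$, so $\iota(\rho_\infty)$ has no other preimage.

Finally, let $\rho_t$ be a smooth path in the stratum with $\rho_0=\rho_\infty$, and let $\rho_t^\epsilon$ be its translate by $\epsilon x_0$. The translates have speed $C|a|$. Let $G_N$ be the function $G$ computed using only the first $N$ letters and a fixed vector. Uniform contraction gives $|G_{N+1}-G_N|\le Ce^{-cN}\sum_{j\le N+1}\|a_j\|$. By Lemma \ref{lem:tails} and \eqref{eq:varbound}, we can therefore approximate $G$ in variance by simple functions, uniformly as $\epsilon\to0$. Hence $\Pb(\dot\rho^\epsilon_t,\dot\rho^\epsilon_t)\to\Pb(\dot\rho_t,\dot\rho_t)$, and $\iota$ does not increase length.

For the reverse inequality, choose a simple $\chi$ which approximates $G$ at $t=0$. By the claim, almost minimizing paths between points near $\iota(\rho_0)$ stay in $\Uc_\delta$, for any given $\delta$. So \eqref{eq:lip} gives
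$$\liminf_{t\to0}\frac{d(\iota(\rho_t),\iota(\rho_0))}{|t|}\ge\frac{|\Cov(\chi,G)|}{\sqrt{h\tau\Var(\chi)}}.$$
The right hand side tends to $\Pb(\dot\rho_0,\dot\rho_0)^{1/2}$ as $\chi\to G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aug}(4)]
Let $\Cc=\{b\}$ be a non-separating curve. Choose $\rho\in\Uc_{\delta'}$ with $\delta'\ll\delta$, and a unit vector $v\in\mathfrak a$ orthogonal to $\log D_b$. Let $\rho_t$ be obtained from $\rho$ by setting $z_b=tv$. This ray changes only crossings with $\|a\|\ge t$. By Corollary \ref{cor:cheap} it has finite length, so it converges to a point $p$ near $\iota(\rho_\infty)$.

Suppose that $p=\iota(\eta)$. Since $\Pb$ is Riemannian and the ray leaves every compact set, $\eta\notin\Hc_d(S)$. By the claim in the previous proof, a sequence $\eta_i\to\eta$ eventually lies in $\Uc_\delta$, where $b$ is the only curve that can be short. So $\eta\in\Hc_d(S-b)$. By \eqref{eq:lip} and \eqref{eq:recover}, the length functions of $\eta$ and $\rho$ are proportional on $S-b$. But runs about $b$ have logarithmically growing length for $\eta$ and linearly growing length for $\rho$. This is a contradiction.
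\end{proof}

\appendix

\section{Analyticity of entropy}

In this appendix, we prove the lemma used in Step 1. It does not follow directly from \cite{BCLS}, because a boundary curve may have some vanishing roots.

\begin{lemma}\label{lem:analytic}
Consider the irreducible system formed by the runs in a collection of pants and the crossings of a collection of curves joining them. Suppose that $l_b>0$ for every curve adjacent to these pants, and that the crossed curves have positive roots. Then the entropy of the system with coordinates $\lambda(x,z)$ is analytic in $\lambda>0$.
\end{lemma}

\begin{proof}
Fix $\lambda_0>0$ and $k$. We claim that
$$M_a(\lambda)=e^{\lambda\omega_a}n^{j_a}\widetilde M_a(\lambda),$$
where $\omega_a\ge c|n|-C$ and $0\le j_a\le e_k$. Here the $\widetilde M_a$ are holomorphic and uniformly bounded on a fixed complex neighborhood of $\lambda_0$, and have norm bounded below at $\lambda_0$.

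For crossings this is clear from \eqref{eq:cross}, with $j_a=0$. For runs, use the spectral decomposition of the product $A(\lambda)$ of two turns. Its eigenvalues are exponentials of linear functions of $\lambda$, so their multiplicities are constant and the spectral projections are holomorphic. The power $j_a$ is the length of the longest chain of lanes with maximal diagonal entry, which is independent of $\lambda$.

By \eqref{eq:add}, the entries of $T\widetilde M_a(\lambda_0)T'$ are bounded above and below. So words of two letters uniformly contract the admissible cones at $\lambda_0$. They continue to contract complex neighborhoods of these cones for $\lambda$ near $\lambda_0$. Therefore the limit vector $\xi$ of an infinite word depends holomorphically on $\lambda$, with uniform H\"older bounds. The potential $\log(\|M_a\xi\|/\|\xi\|)$ is then $\lambda\omega_a+j_a\log n$ plus a holomorphic family of bounded H\"older functions, where the second summand is omitted for crossings.

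Combine these potentials with the weights $t_k$. By \cite[Theorem 2.6.12]{MU}, the pressure of $-t$ times the result is analytic in $(t,\lambda)$ for $t>0$. Its derivative in $t$ is negative, so the lemma follows from the implicit function theorem.
\end{proof}

\end{document}
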